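\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{ej}[teo]{Example}

\begin{document}

\title[Limit laws for dependent random matrices]{Limit laws for eigenvalues and geometric means of dependent random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_N$ be a tuple of random $N\times N$ matrices converging in distribution to a tuple $x$ in a finite von Neumann algebra, and let $p$ be a non--commutative polynomial. We prove that the eigenvalue distribution of $p(X_N)$ converges to the Brown measure of $p(x)$ whenever a small Gaussian perturbation raises the entropy of $X_N$ by only a small multiple of $N^2$. No independence or invariance is required, and every isotropic log--concave law satisfies the condition. This follows from a large deviation bound for Gaussian perturbations whose rate does not depend on the size of the noise. The same bound shows that the eigenvalues of any polynomial in GUE matrices concentrate at speed $N^2$, and that the microstates with the wrong eigenvalue distribution carry strictly less free entropy, when that entropy is finite. As a consequence, the limit laws of Haagerup--Schultz and Tucci govern the geometric means of these matrices when the dimension and the power tend to infinity in any manner.
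\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $(\mathcal N,\tau)$ be a finite von Neumann algebra, and write $\mu_T$ for the Brown measure of $T\in\mathcal N$. Haagerup and Schultz \cite{HS} proved that the geometric means $((T^*)^nT^n)^{1/2n}$ converge in distribution to the radial part of $\mu_T$. By applying this to an $R$--diagonal operator, Tucci \cite{Tu} found the limit law $\mathcal G(\mu)$ of
$$
(T_1^*\cdots T_n^*T_n\cdots T_1)^{1/2n}
$$
for $*$--free identically distributed $T_j$ with $|T_j|^2$ of law $\mu$. Its image under the logarithm is Kargin's distribution of free Lyapunov exponents \cite{Ka}.

\medskip
\noindent One would like these laws to describe large matrices. For a matrix, $\mu_T$ is the empirical eigenvalue distribution, and it is not a continuous function of the $*$--moments: the nilpotent shift converges in $*$--distribution to a Haar unitary. In this paper we show that this discontinuity always costs a definite amount of entropy.

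\medskip
\noindent Fix $\F\in\{\R,\C\}$ and signs $e_1,\dots,e_d$, and consider the Euclidean space
$$
\HH_N=\{X\in M_N(\F)^d: X_i^*=e_iX_i\},\qquad \norm{X}_2^2=\frac1N\sum_i\Tr X_i^*X_i .
$$
Let $G\in\HH_N$ have density proportional to $\exp(-N^2\norm{X}_2^2/2)$. For complex Hermitian matrices, $G$ is a tuple of independent GUE matrices. Fix also $p\in\C\langle x_1,\dots,x_d\rangle$. By taking self--adjoint and skew--adjoint parts, this setting covers all $*$--polynomials in real or complex square matrices. Put
$$
u_X(z)=\tfrac1N\log|\det(z-p(X))|,\qquad u^\eta_X(z)=\tfrac1N\log\det(|z-p(X)|+\eta).
$$
The first function determines the eigenvalues, and the second depends continuously on the moments. With $\Omega_M=[-M,M]^2\subset\C$, the tuples on which the two disagree form the set
$$
\BB_N(M,\delta,\eta)=\Big\{X\in\HH_N:\ \norm{X}_2\le M,\ \int_{\Omega_M}(u_X^\eta-u_X)\,dz>\delta\Big\},
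$$
where $dz$ is area measure. This set shrinks as $\eta$ decreases.

\medskip
\noindent Our main result, Theorem \ref{main}, provides a constant $c>0$ with the following property. For every $\eps\in(0,1]$ there is $\eta>0$ such that, for large $N$,
\begin{equation}\label{eqmain}
\sup_{A\in\HH_N}\PP\big(A+\eps G\in\BB_N(M,\delta,\eta)\big)\le e^{-cN^2}.
\end{equation}
The constant $c$ \emph{does not depend on $\eps$}. For this reason (\ref{eqmain}) applies to laws that are far from Gaussian. Let $h$ denote differential entropy. For a random $X\in\HH_N$ with finite entropy and finite second moment put
$$
I_\eps(X)=h(X+\eps G)-h(X),
$$
with $G$ independent of $X$. We call a sequence $X_N$ \emph{entropy continuous} if
$$
\lim_{\eps\to0}\ \limsup_{N\to\infty}\ N^{-2}I_\eps(X_N)=0 .
$$
If such a sequence converges in distribution to $x$, then
$$
\mu_{p(X_N)}\longrightarrow\mu_{p(x)}\quad\text{for every polynomial } p
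$$
(Theorem \ref{entropy}). Every sequence of log--concave laws whose covariances are bounded below by a multiple of that of $G$ is entropy continuous (Theorem \ref{logconcave}). For GUE matrices, and for a class of shifted Wigner matrices, a fixed deviation from $\mu_{p(x)}$ has probability at most $e^{-cN^2}$ (Theorem \ref{conc}). For any $x$ of finite free entropy, the microstates with such a deviation have strictly smaller free entropy (Theorem \ref{micro}).

\medskip
\noindent Let us compare this with earlier work. \'Sniady \cite{S1} showed that a small Ginibre perturbation of a single matrix restores convergence to the Brown measure. He deduced in \cite{S2} that the microstates of an operator which have the \emph{right} eigenvalue distribution already achieve its free entropy. Theorem \ref{micro} says that the other microstates are exponentially rare.

\medskip
\noindent Convergence for polynomials in independent Wigner matrices was conjectured by Belinschi, \'Sniady and Speicher \cite{BSS}. Polynomials in Ginibre matrices without adjoints were treated by Cook, Guionnet and Husson \cite{CGH} in degree two and by Han \cite{H1} in every degree. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CK} settled the GUE case, with deviation probabilities $O(N^{-q})$ for every $q$. Han \cite{H2} then obtained convergence in probability for independent entries with bounded densities. The speed $N^2$ is classical, and optimal, for one Ginibre matrix \cite{HP}, where the eigenvalue density is explicit.

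\medskip
\noindent Results for dependent entries have relied on extra structure, such as independent rows or the unitary invariance in the single ring theorem \cite{GKZ}. Adamczak and Chafa\"{\i} \cite{AC} proved the circular law for an isotropic log--concave matrix whose law is unconditional, and observed that it can fail without that symmetry. Our results show that the Brown measure is the correct limit in general. We do need a density, so discrete entries are not covered.

\medskip
\noindent The proof uses no probabilistic bound on the least singular value. We first show that the determinant of a tuple in $\BB_N$ can be increased exponentially by a small perturbation which vanishes on any prescribed subspace of small relative dimension. Here we linearize and pass to irreducible blocks, and in the real case we adjoin the transposed pencil, as is done in \cite{H1,H2}. We then let the subspace contain approximate null vectors at about $\kappa N$ random points of the plane, for a small $\kappa$. Either the perturbation expands volume, or it produces eigenvalues exponentially close to many of these points. In both cases we gain a factor $e^{-cN^2}$. Subharmonicity lets us pass from complex to self--adjoint perturbations; it serves the same purpose in \cite{CK}, through a different construction.

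\medskip
\noindent The paper is organized as follows. Section 2 fixes the notation and collects the tools. Section 3 contains the proof of (\ref{eqmain}) and of its consequences. Section 4 gives examples, one of which shows that the speed in (\ref{eqmain}) is optimal. Section 5 returns to geometric means and Lyapunov exponents.

\section{Preliminaries and Notation}

\noindent Constants may always depend on $d$ and $p$. We write $\HH_N^\C=\HH_N+i\HH_N$. This is the space of all complex tuples if $\F=\C$, and of those with $X_i^{T}=e_iX_i$ if $\F=\R$. A tuple $E$ is \emph{supported on} a subspace $H\subset\C^N$ if $E_i=P_HE_iP_H$, and $X_K$ is the compression of $X$ to a subspace $K$. When $\F=\R$, the subspaces denoted by $H$ and $K$, without indices, are assumed stable under complex conjugation.

A random sequence $X_N$ \emph{converges in distribution} to a tuple $x$ in $\mathcal N$, with $x_i^*=e_ix_i$, if $\frac1N\Tr q(X_N)\to\tau(q(x))$ in probability for every polynomial $q$. The Brown measure of $T$ is the probability measure with logarithmic potential $\tau(\log|z-T|)$.

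\medskip
\noindent For a matrix $T$ of any size put
$$
\ell(T)=\tfrac1N\log\det(1+|T|),\qquad \norm{T}_2^2=\tfrac1N\Tr T^*T .
$$
Compression does not increase $\ell$. The singular value inequalities of Rotfel'd, Horn and Weyl \cite{Bh} give
\begin{equation}\label{l1}
\ell(S+T)\le\ell(S)+\ell(T),\quad \ell(ST)\le\ell(S)+\ell(T),\quad \tfrac1N\log|\det(1+T)|\le\ell(T).
\end{equation}
Directly from the definition,
\begin{equation}\label{l2}
\ell(T)\le\sqrt{\operatorname{rank}T/N}\,\norm{T}_2,\qquad \ell(T^{-1})=\ell(T)-\tfrac1N\log|\det T| ,
\end{equation}
and $u_X^\eta(z)-u_X(z)=\ell(\eta(z-p(X))^{-1})$. Also $u_X\le u_X^\eta\le C_M(1+\norm X_2)$ on $\Omega_M$ when $\eta\le1$.

Let $\bar u^{\,r}_X(z)$ be the mean of $u_X$ over the disc $B(z,r)$, so that $\bar u^{\,r}_X\ge u_X$. If $g$ is a monic polynomial, then summing over roots gives
\begin{equation}\label{pot}
\int_\C\log^-|g|\le\frac\pi2\deg g,\qquad \int_\C(u_X^-)^2\le\frac\pi2,\qquad \int_\C(\bar u^{\,r}_X-u_X)=\frac{\pi r^2}4 .
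\end{equation}

\medskip
\noindent We use the usual linearization of $p=\sum_wp_ww$. Let $k$ be the number of words of length less than $\max(1,\deg p)$. For $v=(v_w)\in\C^k\otimes\C^N$ put
$$
(Lv)_\emptyset=(z-p(0))v_\emptyset-\sum_{i,w}p_{x_iw}X_iv_w,\qquad (Lv)_{x_iw}=v_{x_iw}-X_iv_w .
$$
Then $L=L(X,z)$ satisfies $\det L=\det(z-p(X))$, and $(z-p(X))^{-1}$ is a corner of $L^{-1}$. For a tuple $B$ of square matrices write
$$
\Lambda_B(X)=1-\sum_iB_i\otimes X_i .
$$
If $z\ne p(0)$, dividing the first block row of $L$ by $z-p(0)$ produces a pencil $\Lambda_{B(z)}(X)$. We call $B$ \emph{irreducible} if it is non--zero and has no non--trivial invariant subspace.

\medskip
\noindent Relative entropy is denoted by $D(Q\|P)$. We use that it decreases under taking marginals, and that
\begin{equation}\label{DV}
\E_Q\phi\le D(Q\|P)+\log\E_Pe^\phi,\qquad Q(S)\log\frac1{P(S)}\le D(Q\|P)+\log2 .
\end{equation}
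The following three known results are needed only for the applications.

\begin{teo}[\cite{HS,Tu}]\label{HST}
For $T\in\mathcal N$, the law of $((T^*)^nT^n)^{1/2n}$ converges to the image of $\mu_T$ under $z\mapsto|z|$. If $T$ is $R$--diagonal and $|T|^2$ has law $\mu$, this image is $\mathcal G(\mu)$. If $\mu$ is not a point mass, then $\mathcal G(\mu)([0,S_\mu(t-1)^{-1/2}])=t$ for $\mu(\{0\})<t\le1$. Finally, $\mathcal G(\mu^{\boxtimes j})$ is the image of $\mathcal G(\mu)$ under $t\mapsto t^j$.
\end{teo}

\begin{teo}[Klartag--Lehec \cite{KL}]\label{slicing}
A log--concave probability density on $\R^n$ with covariance at least the identity is bounded by $C^n$, where $C$ is absolute.
\end{teo}

\begin{teo}[Pisier {\cite[Chapter 7]{Pi}}]\label{pisier}
For every symmetric convex body $\mathcal K\subset\R^n$ there is a centered ellipsoid $\mathcal E$ such that, for all $t\ge1$, $\mathcal K$ is covered by at most $e^{Cn/t}$ translates of $t\mathcal E$, and $\mathcal E$ by at most $e^{Cn/t}$ translates of $t\mathcal K$. Here $C$ is absolute.
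\end{teo}

\noindent We close this Section with three elementary Lemmas. The first replaces complex parameters by real ones.

\begin{lem}\label{cauchy}
For every $\omega>0$ there is a bounded symmetric random variable $t$, with density at most $2/\pi$, having the following property. If $t_1,t_2,t_3$ are independent copies of $t$, $f\ne0$ is a polynomial of degree at most $q$ in each of three variables, and $\zeta\in\C^3$, then
$$
\E\log|f(t_1,t_2,t_3)|\ge\log|f(\zeta)|-q\Big(\omega+\sum_j|\zeta_j|\Big),\qquad \Var\log|f(t_1,t_2,t_3)|\le Cq^2 .
$$
The constant $C$ is absolute.
\end{lem}

\begin{proof}
Let $s$ be a standard Cauchy variable and $w\in\C$. Then $\E\log|s-w|=\log|\tilde w|$ with $\tilde w=\operatorname{Re}w+i(1+|\operatorname{Im}w|)$. Moreover $|\zeta-w|\le(1+|\zeta|)|\tilde w|$ for $\zeta\in\C$.

The variance of $\log|s-w|$ is bounded uniformly in $w$, since $\E\log^2|s-w|$ is bounded for $|w|\le2$ and $\E\log^2|1-s/w|$ is bounded for $|w|\ge2$. Let $t$ be $s$ conditioned on $|s|\le t_*$. For large $t_*$ this at most doubles the density and the variance. By Cauchy--Schwarz it changes the mean of $\log|s-w|$ by at most $\omega/3$, uniformly in $w$.

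Now factor $f$ in one variable at a time. This gives the first inequality and, by the Efron--Stein inequality, the second.
\end{proof}

\noindent The second Lemma says that random points are rarely very close to the eigenvalues. Divide a square $\Omega$ into $m\le N$ equal squares $Q_j$, and fix an integer $n_0\ge1$. Call $Q_j$ \emph{crowded} for $X$ if the concentric square with triple side contains more than $n_0$ eigenvalues of $p(X)$. At most $16N/n_0$ squares are crowded. For $\mathbf z=(z_j)\in\prod_jQ_j$ put
$$
\xi_j(X,\mathbf z)=\frac1{|Q_j|}\int_{Q_j}u_X\,dz-u_X(z_j),\qquad \Xi(X,\mathbf z)=\sum_{Q_j\text{ not crowded}}\xi_j(X,\mathbf z).
$$

\begin{lem}\label{grid}
If $X$ is fixed and the $z_j\in Q_j$ are independent and uniform, then $\E\exp(N\Xi/n_0)\le\exp(CN^{3/2})$, with $C$ absolute.
\end{lem}

\begin{proof}
Let $s$ be the side of $Q_j$. An eigenvalue $w$ in the triple square contributes at most $\log(5s/|z_j-w|)$ to $N\xi_j$, and $\E(5s/|z_j-w|)\le C$. By H\"older's inequality, these eigenvalues contribute a factor at most $C$ for each square that is not crowded. Any other eigenvalue $w$ contributes at most $\sqrt2\,s/\operatorname{dist}(w,Q_j)$ to $N\xi_j$. For fixed $w$ these numbers add up to at most $C\sqrt m$. Hence the expectation is at most $C^m\exp(CN\sqrt m)$.
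\end{proof}

\noindent The third Lemma is a form of Girko's Hermitization.

\begin{lem}\label{girko}
Let $\UU$ be a weak neighborhood of $\mu_{p(x)}$. There are $M,\delta,\eta_0>0$ such that, for each $\eta\le\eta_0$, one can find $s>0$ and a neighborhood $\OO$ of the distribution of $x$, defined by finitely many moments, with this property. If $X,X'\in\HH_N$, the distribution of $X$ is in $\OO$, $\norm{X'-X}_2\le s$ and $\mu_{p(X')}\notin\UU$, then $X'\in\BB_N(M,\delta,\eta)$.
\end{lem}

\begin{proof}
Take $M>\norm{p(x)}+\norm x_2+1$ and define $u_x,u_x^\eta$ using $\tau$. Convergence of potentials to $u_x$ in $L^1(\Omega_M)$ forces weak convergence of the corresponding probability measures, because $\mu_{p(x)}$ is supported in the interior of $\Omega_M$. So there is $\delta$ such that $\norm{u_{X'}-u_x}_{L^1(\Omega_M)}\le4\delta$ implies $\mu_{p(X')}\in\UU$. It remains to make each of
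$$
u_x^\eta-u_x,\qquad u_X^\eta-u_x^\eta,\qquad u_{X'}^\eta-u_X^\eta
$$
at most $\delta$ in $L^1(\Omega_M)$. For the first we choose $\eta_0$ by monotone convergence. The second tends to zero pointwise and boundedly as the moments of $X$ tend to those of $x$, which gives $\OO$. The third is bounded in modulus by $\ell((p(X')-p(X))/\eta)$. Telescope each monomial and distribute the small factor $s$ among its letters. Then (\ref{l1}) and (\ref{l2}) show that this bound tends to zero with $s$, uniformly in $N$.
\end{proof}

\section{Main Results}

\noindent The first three Lemmas of this Section are deterministic. Put
$$
\theta=[8k(d+1)(2+d+2k)]^{-1}.
$$
We begin by showing that the inverse of an irreducible pencil is controlled wherever its determinant is nearly maximal.

\begin{lem}\label{key}
Let $B$ be irreducible of size at most $k$, let $\Lambda=\Lambda_B$ and $M\ge1$. There are $C,N_0$ such that the following holds for $N\ge N_0$ and $\lambda\ge1$. Let $X\in\HH_N^\C$ satisfy $\norm X_2\le M$ and $|\det\Lambda(X)|\ge e^{-MN}$, and let $H$ have codimension at most $\theta N$. Assume that for some complex linear functional $\varphi$,
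\begin{equation}\label{nearmax}
|e^{-\varphi(E)}\det\Lambda(X+E)|\le e\,|\det\Lambda(X)|
\end{equation}
for all $E\in\HH_N^\C$ supported on $H$ with $N\norm E_2^2\le1/\lambda$. Then
$$
\norm{(1\otimes P_H)\Lambda(X)^{-1}(1\otimes P_H)}\le C\lambda^{2k^2}.
$$
\end{lem}

\begin{proof}
If $\F=\R$ put $\tilde B_i=e_iB_i^T$, so that $\Lambda_{\tilde B}(X)=\Lambda(X)^T$. Let $\hat B=B\oplus\tilde B$ if $\F=\R$ and $\tilde B$ is not similar to $B$, and let $\hat B=B$ otherwise. It acts on $\C^{k'}$ with $k'\le2k$. Let $\mathcal A$ be the algebra of all matrices preserving each of its one or two summands. Write
$$
R=\Lambda_{\hat B}(X)^{-1},\qquad R(b,a)=(1\otimes b^*)R(1\otimes a)\in\mathcal A\quad(a,b\in\C^N).
$$
Suppose that the Lemma is false. Then there is a sequence of counterexamples, with $N\to\infty$, and there are unit vectors $a,b\in H$ such that $\norm{R(b,a)}/\lambda^{2k^2}\to\infty$. We take limits along a fixed free ultrafilter, and put $T=\lim R(b,a)/\norm{R(b,a)}\ne0$.

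\smallskip
\emph{Step 1: a generating set for $\mathcal A$.} By (\ref{l2}), $\ell(R)$ and $\ell(X_i)$ are bounded. Hence each of these matrices has at most $\theta N$ singular values above some constant. Let $H_0$ consist of the vectors of $H$ orthogonal to the corresponding right singular vectors of the $X_i$, and to the components of those of $R$. Its codimension is at most $(1+d+2k)\theta N$. The $X_i$ are uniformly bounded on $H_0$, and $R$ is uniformly bounded on $\C^{k'}\otimes H_0$.

For a sequence of subspaces $H'\subset H_0$ of bounded codimension in $H_0$, let $\mathcal S(H')$ be the span of all limits of $R(b',a')$ with $a',b'\in H'$ bounded. Choose such a sequence $H_1$ for which $\mathcal S=\mathcal S(H_1)$ has minimal dimension. Then $\mathcal S(H')=\mathcal S$ whenever $H'$ has bounded codimension in $H_1$. The subspace
$$
H_2=\{a'\in H_1: X_ia'\in H_1\text{ for all }i\}
$$
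eventually has codimension at most $N/8k$ in $\C^N$. We claim:
\begin{itemize}
\item[($*$)] if $V\subset W\subset\C^{k'}$ and every limit of $R(b',a')$, with $b'\in H_1$ and $a'\in H_2$ bounded, maps $W$ into $V$, then $V=W$.
\end{itemize}
Indeed, the hypothesis says that the norm of $(P_{V^\perp}\otimes P_{H_1})R$ on $W\otimes H_2$ tends to zero. If $V\ne W$, then
$$
\dim(W\otimes H_2)\ge N\dim V+\tfrac34N>\operatorname{codim}(V^\perp\otimes H_1).
$$
So there is a unit vector $y\in W\otimes H_2$ with $Ry\in V^\perp\otimes H_1$, and $Ry\to0$. This is impossible, because $\Lambda_{\hat B}(X)$ is uniformly bounded on $\C^{k'}\otimes H_1$.

Let $\mathcal A'\subset\mathcal A$ be spanned by the non--empty products of the matrices $S\hat B_i$, $S\in\mathcal S$. Suppose that $V$ is invariant under $\mathcal A'$. The identity
$$
R(b',a')=(b'^*a')1+\sum_iR(b',X_ia')\hat B_i
$$
shows that ($*$) applies to $W=V+\sum_i\hat B_iV$. Thus $V$ is invariant under $\hat B$. Also $\mathcal A'$ does not vanish on a summand $W$. Otherwise $\mathcal S$ would vanish on $\sum_i\hat B_iW=W$, contradicting ($*$) with $V=0$. Hence the summands are simple $\mathcal A'$--modules. If there are two, they are not isomorphic, since the graph of an isomorphism would be invariant under $\hat B$. By the theorems of Burnside and Wedderburn, $\mathcal A'=\mathcal A$.

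\smallskip
\emph{Step 2: a Taylor coefficient.} Some $T\hat B_{i_0}$ is non--zero, and the trace pairing on $\mathcal A$ is non--degenerate. So there are $1\le q\le2k^2$, indices $i_j$ and matrices $S_j\in\mathcal S$ with
\begin{equation}\label{word}
\Tr(T\hat B_{i_0}S_1\hat B_{i_1}\cdots S_q\hat B_{i_q})\ne0 .
\end{equation}
Let pair number $0$ be $(b_q,a_0)=(b,a)$. We choose pair number $j$, denoted by $(b_{j-1},a_j)$, successively for $j=1,\dots,q$. Let group $j$ consist of the vectors of pair $j$ and their complex conjugates. We require $R(y,y')=0$ whenever $y$ and $y'$ belong to different groups. At each stage it suffices to take the new vectors in a certain subspace $H'$ of bounded codimension in $H_1$. Since $\mathcal S(H')=\mathcal S$, we can choose them of norm at most one so that (\ref{word}) persists with $S_j$ replaced by $\lim R(b_{j-1},a_j)$. Thus
$$
\Theta=\Tr\big(R(b_q,a_0)\hat B_{i_0}R(b_0,a_1)\hat B_{i_1}\cdots R(b_{q-1},a_q)\hat B_{i_q}\big)
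$$
satisfies $|\Theta|/\lambda^{2k^2}\to\infty$ along the ultrafilter.

Let $E^{(j)}$ be the tuple whose only non--zero entry, in position $i_j$, is $a_jb_j^*$ if $\F=\C$, and $a_jb_j^*+e_{i_j}(a_jb_j^*)^T$ if $\F=\R$. Put $E(t)=\sum_{j=0}^qt_jE^{(j)}$ and $Z(t)=\sum_iB_i\otimes E(t)_i$. Near $t=0$,
$$
\log\frac{\det\Lambda(X+E(t))}{\det\Lambda(X)}=-\sum_{n\ge1}\frac1n\Tr\big[(\Lambda(X)^{-1}Z(t))^n\big].
$$
Consider the coefficient of $t_0\cdots t_q$. Regard $a_jb_j^*$ as an edge from group $j$ to group $j+1$ modulo $q+1$, and its transpose as the reversed edge. By our choice of vectors, a non--zero term corresponds to a closed walk using each edge of this cycle once.

For $\F=\C$ only the forward walk occurs, and the coefficient is $-\Theta$. For $\F=\R$ the backward walk occurs too. By transposing, we see that its contribution is that of the forward walk with $\tilde B$ in place of $B$. The coefficient is therefore $-2\Theta$ if $\tilde B$ is similar to $B$, and $-\Theta$ otherwise.

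By (\ref{nearmax}), the function $g(t)=e^{-\varphi(E(t))}\det\Lambda(X+E(t))/\det\Lambda(X)$ is bounded by $e$ on a polydisc of radius $c\lambda^{-1/2}$, and $g(0)=1$. By Schwarz's Lemma, $\log g$ is holomorphic and uniformly bounded on the polydisc of one eighth that radius. As $q\ge1$, $\varphi$ does not affect our coefficient. Cauchy's estimate gives $|\Theta|\le C\lambda^{(q+1)/2}\le C\lambda^{2k^2}$, a contradiction.
\end{proof}

\noindent Next we recover the regularized determinant by a perturbation that avoids a given subspace.

\begin{lem}\label{repair}
Let $M\ge1$ and $\gamma>0$. Let $B$ be irreducible of size at most $k$ with $\norm{B_i}\le M$, and let $\Lambda=\Lambda_B$. There are $\eta>0$ and $N_0$ such that the following holds for $N\ge N_0$. Let $X\in\HH_N$ satisfy $\norm X_2\le M$ and $|\det\Lambda(X)|\ge e^{-MN}$. Let $\dim K\le\kappa N$ with $\kappa\le\theta$, and assume that $\Lambda(X_K)$ is invertible. Then some $E\in\HH_N^\C$, supported on $K^\perp$, satisfies $\norm E_2\le\gamma$ and
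$$
\frac1N\log\Big|\frac{\det\Lambda(X+E)}{\det\Lambda(X)}\Big|\ \ge\ \ell(\eta\Lambda(X)^{-1})-\gamma-5\ell(\Lambda(X_K)^{-1})-C_0\sqrt\kappa .
$$
Here $C_0$ depends only on $k,d,M$.
\end{lem}

\begin{proof}
Let $N\nu(s)$ be the number of singular values of $\Lambda(X)$ below $2e^{-s}$. Then $\int_0^\infty\nu(s)\,ds\le2\ell(\Lambda(X)^{-1})\le C$. Given a large $s_0$, we can therefore find $s\in[s_0,s_0^2]$ with $s\nu(s)\le C/\log s_0$. Put $\lambda=e^{8s}$ and $\eta=e^{-4s_0^2}$. Let $E$ maximize
$$
\log|\det\Lambda(X+E)|-\lambda N\norm E_2^2
$$
among the tuples of $\HH_N^\C$ supported on $K^\perp$. The first term is at most $CN(1+\norm E_2)$. So the maximum exists, and comparison with $E=0$ gives $\norm E_2\le Ce^{-4s}$.

By maximality, (\ref{nearmax}) holds at $X+E$ with $\varphi(E')=2\lambda\sum_i\Tr E_i^*E_i'$. Let $R=\Lambda(X+E)^{-1}$, and let $S$ be its compression by $1\otimes P_{K^\perp}$. Lemma \ref{key}, with a larger $M$, gives $\norm S\le e^{Cs}$.

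The matrix $Z=\sum_iB_i\otimes E_i$ has at most $Ce^{-6s}N$ singular values above $e^{-s}$. Hence $R$, and therefore $S$, has at most $(\nu(s)+Ce^{-6s})N$ singular values above $e^s$. It follows that
\begin{equation}\label{smallS}
\ell(e^{-2s}S)\le ke^{-s}+Cs\big(\nu(s)+e^{-6s}\big)\le C/\log s_0 .
\end{equation}

Decompose $\Lambda(X+E)$ along $K\oplus K^\perp$. Its first diagonal block is $\Lambda_K=\Lambda(X_K)$. Its off--diagonal blocks $F,F'$ do not depend on $E$ and have rank at most $k\kappa N$. Extending all blocks by zero, we have the Schur complement formula
$$
R=\Lambda_K^{-1}+(1-\Lambda_K^{-1}F)\,S\,(1-F'\Lambda_K^{-1}).
$$
By (\ref{l1}) and (\ref{l2}),
\begin{equation}\label{smallR}
\ell(e^{-2s}R)\le4\ell(e^{-2s}S)+5\ell(\Lambda_K^{-1})+C_0\sqrt\kappa .
\end{equation}

Finally, let $\Lambda(X)=U|\Lambda(X)|$ be the polar decomposition. Taking determinants in $\Lambda(X)+\eta U=\Lambda(X+E)(1+R(Z+\eta U))$, we get
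$$
\ell(\eta\Lambda(X)^{-1})-\frac1N\log\Big|\frac{\det\Lambda(X+E)}{\det\Lambda(X)}\Big|\le\ell(e^{-2s}R)+\ell(e^{2s}(Z+\eta U)).
$$
The last term is at most $Ce^{-2s}$. Now use (\ref{smallS}) and (\ref{smallR}), and take $s_0$ large.
\end{proof}

\noindent We now return to the polynomial $p$. The order of the quantifiers in the next Lemma is what will make the rate independent of $\eps$.

\begin{lem}\label{gain}
Given $M\ge1$ and $\delta\in(0,1)$, there are $\beta,\kappa,r\in(0,1)$ with the following property. For every $\gamma>0$ there are $\eta>0$ and $N_0$ such that, if $N\ge N_0$, $X\in\BB_N(M,\delta,\eta)$ and $\dim K\le\kappa N$, then
$$
u_{X+E}(z_0)>\bar u^{\,r}_X(z_0)+\beta
$$
for some $z_0\in\Omega_M$ and some $E\in\HH_N^\C$ supported on $K^\perp$ with $\norm E_2<\gamma$.
\end{lem}

\begin{proof}
Put $\delta_1=\delta/(2|\Omega_M|)$ and $\beta=\delta_1/(24k^3)$. For $\eta\le1$, the function $u_X^\eta-u_X$ is bounded in $L^2(\Omega_M)$ by (\ref{pot}). If $X\in\BB_N(M,\delta,\eta)$, it is therefore at least $\delta_1$ on a subset of $\Omega_M$ of area at least $a=a(M,\delta)>0$. By (\ref{pot}) again, we can fix $M_1$ large and $r,\kappa$ small so that, on a part $Z$ of this set of area at least $a/2$,
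\begin{gather*}
|z-p(0)|\ge1/M_1,\qquad u_X(z)\ge-M_1,\qquad \bar u^{\,r}_X(z)\le u_X(z)+\beta,\\
\tfrac1N\log|\det(z-p(X_K))|\ge-\beta .
\end{gather*}

Fix $z\in Z$ and let $\Lambda=\Lambda_{B(z)}$. Then $\ell(M_1\eta\Lambda(X)^{-1})\ge\delta_1$. In a suitable orthonormal basis, $B(z)$ is block upper triangular, and each diagonal block is irreducible or zero. Write $\Lambda(X)=\Lambda_0-U$, where $\Lambda_0$ is the block diagonal part. Then $\Lambda(X)^{-1}=\sum_{j<k}(\Lambda_0^{-1}U)^j\Lambda_0^{-1}$. If $\sigma=(M_1\eta)^{1/2k}\le1$, (\ref{l1}) gives
$$
\delta_1\le k^2\ell(\sigma\Lambda_0^{-1})+k^2\ell(\sigma U)\le k^2\ell(\sigma\Lambda_0^{-1})+C\sigma .
$$
So for small $\eta$ some irreducible diagonal block $\Lambda'$ satisfies $\ell(\sigma\Lambda'(X)^{-1})\ge12\beta$.

The determinant of every block is at most $e^{CN}$ in modulus, and their product is at least $e^{-CN}$. Hence $X$ and $\Lambda'$ satisfy the bounds required in Lemma \ref{repair}, with a constant depending only on $M$ and $M_1$. By (\ref{l2}),
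$$
\ell(\Lambda'(X_K)^{-1})\le\ell(\Lambda(X_K)^{-1})\le\beta+C\sqrt\kappa ,
$$
where $C$ too depends only on $M$ and $M_1$. Decrease $\kappa$ so that $\kappa\le\theta$ and $(5C+C_0)\sqrt\kappa\le\beta$. This fixes $\beta,\kappa,r$.

Suppose that the conclusion fails for some $\gamma$. Then there are counterexamples with $\eta\to0$ and $N\to\infty$. Their sets $Z$ have area at least $a/2$, so some point $z_0$ lies in infinitely many of them. The blocks of $B(z_0)$ are finitely many fixed tuples. Apply Lemma \ref{repair} to them, with a parameter $\gamma'<\min(\beta,\gamma\beta/k)$. Eventually $\sigma$ is smaller than the $\eta$ which that Lemma provides. We obtain $E_0$ supported on $K^\perp$ with $\norm{E_0}_2\le\gamma'$ and
$$
|\det\Lambda'(X+E_0)|\ge e^{5\beta N}|\det\Lambda'(X)| .
$$
Factor $\det\Lambda(X+\zeta E_0)=f_1(\zeta)f_2(\zeta)$, where $f_1$ comes from $\Lambda'$, and let $r_1=k/\beta$. The mean of $\log|f_2|$ on $|\zeta|=r_1$ is at least $\log|f_2(0)|$. Since $|1-w|\le(1+1/r_1)\max(r_1,|w|)$ and $\deg f_1\le kN$, Jensen's formula shows that the mean of $\log|f_1|$ is at least $\log|f_1(1)|-\beta N$. Hence for some $\zeta$ on this circle,
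$$
u_{X+\zeta E_0}(z_0)\ge u_X(z_0)+4\beta\ge\bar u^{\,r}_X(z_0)+3\beta .
$$
As $\norm{\zeta E_0}_2<\gamma$, this is a contradiction.
\end{proof}

\noindent We can now prove the main Theorem.

\begin{teo}\label{main}
For every polynomial $p$ and all $M,\delta>0$ there is $c>0$ with the following property. For each $\eps\in(0,1]$ there are $\eta>0$ and $N_0$ such that
$$
\PP\big(A+\eps G\in\BB_N(M,\delta,\eta)\big)\le e^{-cN^2}
$$
for all $N\ge N_0$ and all $A\in\HH_N$.
\end{teo}

\begin{proof}
We may assume $M\ge1>\delta$. Take $\beta,\kappa,r$ from Lemma \ref{gain}, and put
$$
\Omega=\Omega_{M+1},\qquad \beta_1=\frac{\pi r^2\beta}{2|\Omega|},\qquad \alpha=\frac\beta{8k},\qquad m=\big\lfloor\sqrt{\kappa N/2k}\big\rfloor^2 .
$$
For large $N$ we have $m\ge\kappa N/4k$. Below we choose a large integer $n_0$, then a small $\vartheta$, and last a small $\gamma$. Only $\gamma$ will depend on $\eps$. Let $\omega=\beta_1/(8kn_0)$, and let $t_*$ bound the variable $t$ of Lemma \ref{cauchy}. Put $b=2t_*\gamma/\alpha$, and assume $\vartheta t_*\le1$ and $b\le1$. Let $\eta$ be given by Lemma \ref{gain}, and write $\BB=\BB_N(M,\delta,\eta)$.

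\smallskip
\emph{Step 1: auxiliary vectors.} Let $X=A+\eps G$. Divide $\Omega$ into $m$ equal squares $Q_j$, and choose independently uniform points $z_j\in Q_j$ and standard complex Gaussian vectors $w_j\in\C^k\otimes\C^N$. Put $v_j=L(X,z_j)^{-1}w_j$. The law $P$ of $(X,\mathbf z,\mathbf v)$ has density proportional to
\begin{equation}\label{density}
\rho(X,\mathbf z,\mathbf v)=\exp\Big(-\frac{N^2\norm{X-A}_2^2}{2\eps^2}+2N\sum_ju_X(z_j)-\sum_j\norm{L(X,z_j)v_j}^2\Big).
\end{equation}
Let $K$ be spanned by the components of the $v_j$ and their conjugates. It depends only on $\mathbf v$, and $\dim K\le2km\le\kappa N$. The last sum in (\ref{density}) is unchanged when we add to $X$ a tuple supported on $K^\perp$.

Let $J=-\log P(X\in\BB)$, which we may assume finite. From now on $(X,\mathbf z,\mathbf v)$ has the law $P$ conditioned on $X\in\BB$. Then $\mathbf z$ is still uniform and independent of $X$.

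\smallskip
\emph{Step 2: a random perturbation.} Take $z_0$ and $E$ from Lemma \ref{gain} for the pair $(X,K)$. The inequalities there are strict, so we can choose $z_0$, and a tuple whose compression is $E$, from fixed countable dense sets. This makes the choice measurable. Write $E=\alpha(E'+iE'')$ with $E',E''\in\HH_N$.

Let $\HH'$ be the space of tuples in $\HH_N$ supported on $K^\perp$, and let $G'$ be the projection onto $\HH'$ of a new independent copy of $G$. With independent $t_1,t_2,t_3$ from Lemma \ref{cauchy}, define
$$
\sigma=\vartheta\eps t_1,\qquad S=t_2E'+t_3E'',\qquad Y=\sigma G'+S,\qquad X'=X+Y .
$$
Then $\norm S_2\le b$, and $Y\in\HH'$ has mean zero given $(X,\mathbf z,\mathbf v)$. We will bound $D(P'\|P)$ from both sides, where $P'$ is the law of $(X',\mathbf z,\mathbf v)$.

For each $z$, $\det(z-p(X'))$ has degree at most $kN$ in each $t_i$. Let $\E_t$ denote the average over the $t_i$. Lemma \ref{cauchy}, at $\zeta=0$ and at $\zeta=(0,\alpha,i\alpha)$, gives
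\begin{equation}\label{mono}
\E_tu_{X'}(z)\ge u_X(z)-k\omega\quad(z\in\C),\qquad \E_tu_{X'}(z_0)\ge\bar u^{\,r}_X(z_0)+\beta/2 .
\end{equation}
Use the second inequality together with $\bar u^{\,r}_{X'}(z_0)\ge u_{X'}(z_0)$ on the disc $B(z_0,r)\subset\Omega$, and the first one everywhere else. We obtain
\begin{equation}\label{means}
\begin{gathered}
\E\frac1{|\Omega|}\int_\Omega(u_{X'}-u_X)\,dz\ge\beta_1-k\omega,\\
a:=\E\frac1m\sum_{j=1}^m\big(u_{X'}(z_j)-u_X(z_j)\big)\ge-k\omega .
\end{gathered}
\end{equation}

On $\Omega$ we have $u_{X'}\le C(1+\norm{G'}_2)$. By (\ref{mono}), the variance bound of Lemma \ref{cauchy}, and (\ref{pot}),
$$
\frac1m\sum_j\E\big(u_{X'}(z_j)^-\big)^2\le C+\frac Cm\sum_j\E\big(u_X(z_j)^-\big)^2\le C .
$$
So the expectations in (\ref{means}) are finite, and
\begin{equation}\label{second}
\frac1m\sum_j\E\big(\xi_j(X',\mathbf z)^+\big)^2\le C_1^2 ,
\end{equation}
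where $C_1$ depends only on $M$, $d$ and $p$.

\smallskip
\emph{Step 3: the lower bound.} The proportion of squares crowded for $X'$ is at most $64k/(\kappa n_0)$. Fix $n_0$ so that $C_1\sqrt{64k/(\kappa n_0)}\le\beta_1/4$. Since $\mathbf z$ is independent of $X$, we have $\E\xi_j(X,\mathbf z)=0$. Hence (\ref{means}) gives
$$
\frac1m\sum_j\E\xi_j(X',\mathbf z)\ge\beta_1-k\omega-a .
$$
By (\ref{second}) and Cauchy--Schwarz, the crowded squares contribute at most $\beta_1/4$ to the left side. Now (\ref{DV}) with $\phi=N\Xi/n_0$ and Lemma \ref{grid} yield
\begin{equation}\label{lower}
D(P'\|P)\ge\frac{Nm}{n_0}\Big(\frac34\beta_1-k\omega-a\Big)-CN^{3/2}.
\end{equation}

\smallskip
\emph{Step 4: the upper bound.} Compare the law of $(X',\mathbf z,\mathbf v,t_1,t_2,t_3,Y)$ with the following reference law. The first three variables have law $P$, the $t_i$ are independent of them and have the same law as before, and $Y$ is conditionally distributed as $\sqrt{\sigma^2+b^2}\,G'$.

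For fixed $\mathbf v$, the map $(X,Y)\mapsto(X+Y,Y)$ preserves Lebesgue measure on $\HH_N\times\HH'$. The relative entropy of the two extended laws, which dominates $D(P'\|P)$, is therefore
$$
J+\E\log\frac{\rho(X,\mathbf z,\mathbf v)}{\rho(X',\mathbf z,\mathbf v)}+\E\,D\big(S+\sigma G'\,\big\|\,\sqrt{\sigma^2+b^2}\,G'\big).
$$
In the last term $S$, $\sigma$ and $K$ are held fixed inside $D$. Since $Y$ is centered and supported on $K^\perp$, the middle term equals
$$
\frac{N^2\,\E\norm Y_2^2}{2\eps^2}-2Nma\le\frac{N^2}2\Big(d\vartheta^2t_*^2+\frac{b^2}{\eps^2}\Big)-2Nma .
$$
As $\dim\HH'\le dN^2$, the Gaussian relative entropy is at most
$$
\frac{dN^2}2\log\Big(1+\frac{b^2}{\sigma^2}\Big)+\frac{N^2b^2}{2(\sigma^2+b^2)}\le\frac{(d+1)N^2}2\log\Big(1+\frac{b^2}{\sigma^2}\Big).
$$
Its expectation is at most $2(d+1)N^2b/(\vartheta\eps)$, because $t_1$ has density at most $2/\pi$ and $\int_\R\log(1+y^2/t^2)\,dt=2\pi y$. Thus
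\begin{equation}\label{upper}
D(P'\|P)\le J-2Nma+N^2\Big(\frac{d\vartheta^2t_*^2}2+\frac{b^2}{2\eps^2}+\frac{2(d+1)b}{\vartheta\eps}\Big).
\end{equation}

\smallskip
\emph{Step 5: conclusion.} Put $c=\kappa\beta_1/(32kn_0)$, which does not depend on $\eps$. Since $a\ge-k\omega$,
$$
Nm\Big(2a+\frac{3\beta_1/4-k\omega-a}{n_0}\Big)\ge Nm\Big(\frac{3\beta_1}{4n_0}-2k\omega\Big)=\frac{Nm\beta_1}{2n_0}\ge4cN^2 .
$$
Choose $\vartheta$, and then $\gamma$, so that the last bracket in (\ref{upper}) is at most $2c$. Then (\ref{lower}) and (\ref{upper}) give $J\ge2cN^2-CN^{3/2}$. Hence $J\ge cN^2$ for large $N$, uniformly in $A$.
\end{proof}

\noindent The first consequence concerns laws with arbitrary dependence.

\begin{teo}\label{entropy}
With $c,\eps,\eta,N_0$ as in Theorem \ref{main} and $N\ge N_0$, every random $X\in\HH_N$ with finite entropy and finite second moment satisfies
\begin{equation}\label{eqent}
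\PP\big(X\in\BB_N(M,\delta,\eta)\big)\le\frac{I_\eps(X)+\log2}{cN^2}.
\end{equation}
If $X_N$ is entropy continuous and converges in distribution to $x$, then $\mu_{p(X_N)}\to\mu_{p(x)}$ weakly in probability, for every polynomial $p$.
\end{teo}

\begin{proof}
Let $f$ and $f_\eps$ be the densities of $X$ and of $A=X+\eps G$. Let $Q$ be the law of $(X,A)$, and let $P$ be the law of $(A+\eps\tilde G,A)$, where $\tilde G$ is an independent copy of $G$. Since the Gaussian density is even,
\begin{equation}\label{ratio}
\frac{dQ}{dP}(X,A)=\frac{f(X)}{f_\eps(A)} .
\end{equation}
So $D(Q\|P)=I_\eps(X)$. Under $P$, the first coordinate lies in $\BB_N(M,\delta,\eta)$ with probability at most $e^{-cN^2}$. Now (\ref{DV}) gives (\ref{eqent}).

Given a neighborhood $\UU$ of $\mu_{p(x)}$, take $M,\delta,\eta_0$ from Lemma \ref{girko}. We may always decrease $\eta$ below $\eta_0$. For every $\eps$ we obtain
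$$
\limsup_N\PP(\mu_{p(X_N)}\notin\UU)\le c^{-1}\limsup_NN^{-2}I_\eps(X_N).
$$
Since $c$ is independent of $\eps$, we can let $\eps\to0$.
\end{proof}

\noindent For independent coordinates we keep the full speed. The next Theorem includes GUE, GOE, and real and complex Ginibre matrices.

\begin{teo}\label{conc}
Let $X_N=A_N+N^{-1}\sum_j\xi_jb_j$, where $A_N\in\HH_N$ is deterministic and $(b_j)$ is an orthonormal basis of $\HH_N$. Assume that the $\xi_j$ are independent, with a fixed common law which has a bounded density and satisfies a logarithmic Sobolev inequality. If $X_N$ converges in distribution to $x$, then for every $p$ and every weak neighborhood $\UU$ of $\mu_{p(x)}$ there is $c'>0$ such that, for large $N$,
$$
\PP(\mu_{p(X_N)}\notin\UU)\le e^{-c'N^2}.
$$
\end{teo}

\begin{proof}
Take $M,\delta,\eta_0$ from Lemma \ref{girko} and $c$ from Theorem \ref{main}. The ratio (\ref{ratio}) is now a product of at most $dN^2$ independent copies of $Z=f(\xi)/f_\eps(\xi+\eps g)$. Here $g$ is standard normal, and $f,f_\eps$ are the one--dimensional densities.

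Continuity of translation in $L^1$ shows that $Z\to1$ in probability as $\eps\to0$. Also $\E Z^{1/2}\le\norm f_\infty^{1/2}\int f_\eps^{1/2}$ is bounded, because $\xi$ has a second moment. So we can fix $\eps$ with $\E Z^{1/4}\le e^{c/16d}$, and a corresponding $\eta\le\eta_0$. Splitting according to whether the ratio exceeds $e^{cN^2/2}$, we get
$$
\PP\big(X_N\in\BB_N(M,\delta,\eta)\big)\le e^{-cN^2/2}+e^{-cN^2/16}.
$$
Take $\OO$ and $s$ from Lemma \ref{girko}. The tuples with distribution in $\OO$ eventually have probability at least $1/2$. By the dimension--free concentration implied by the logarithmic Sobolev inequality \cite{Le}, $X_N$ is within distance $s$ of such a tuple, except with probability $2e^{-c_1s^2N^2}$. Lemma \ref{girko} finishes the proof.
\end{proof}

\noindent For the next Theorem let $\F=\C$ and $e_i=1$. Let $\Gamma_R(\OO,N)$ be the set of $X\in\HH_N$ with $\norm{X_i}\le R$ and distribution in $\OO$. Voiculescu's free entropy \cite{Vo} is
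$$
\chi(x)=\sup_R\,\inf_\OO\,\limsup_N\Big(N^{-2}\log\vol\Gamma_R(\OO,N)+\frac d2\log N\Big),
$$
where $\OO$ runs over the neighborhoods of the distribution of $x$, and volume is taken for the unnormalized Hilbert--Schmidt norm. Define $\chi(x;p,\UU)$ in the same way, but keeping only the microstates with $\mu_{p(X)}\notin\UU$.

\begin{teo}\label{micro}
For every $x$, every $p$ and every weak neighborhood $\UU$ of $\mu_{p(x)}$, there is $c>0$ such that $\chi(x;p,\UU)\le\chi(x)-c$.
\end{teo}

\begin{proof}
Take $M,\delta,\eta_0,c$ as before, and fix $R$ and $\OO$. Choose $\eps\le1$ and $\OO'$ so that $X+\eps Y\in\Gamma:=\Gamma_{R+3}(\OO,N)$ whenever $X\in\Gamma_R(\OO',N)$ and $\norm{Y_i}\le3$. Let $\eta\le\eta_0$ correspond to $\eps$. By Lemma \ref{girko} we can shrink $\OO'$ so that
$$
\Gamma'=\{X\in\Gamma_R(\OO',N):\mu_{p(X)}\notin\UU\}\subset\BB_N(M,\delta,\eta).
$$
For large $N$, all $\norm{G_i}\le3$ with probability at least $1/2$. Hence
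$$
\tfrac12\vol\Gamma'\le\int_{\Gamma'}\PP(X+\eps G\in\Gamma)\,dX=\int_\Gamma\PP(A+\eps G\in\Gamma')\,dA\le e^{-cN^2}\vol\Gamma .
$$
The constant $c$ depends neither on $R$ nor on $\OO$, and the result follows.
\end{proof}

\noindent Finally we treat log--concave laws. The proof combines the convexity argument of Cover and Zhang \cite{CZ} with a volumetric estimate in the spirit of Giannopoulos and Milman \cite{GM}.

\begin{teo}\label{logconcave}
Let $X_N\in\HH_N$ have a log--concave density whose covariance is at least $\sigma^2$ times that of $G$, for a fixed $\sigma>0$. Then, with $C$ absolute,
$$
I_\eps(X_N)\le Cd\,(\eps/\sigma)^{1/5}N^2\qquad(0<\eps\le\sigma).
$$
In particular, if $X_N$ converges in distribution to $x$, then $\mu_{p(X_N)}\to\mu_{p(x)}$ weakly in probability, for every polynomial $p$.
\end{teo}

\begin{proof}
After rescaling, let $X\in\R^n$ have density $e^{-V}$, with $V$ convex and lower semicontinuous, and covariance at least the identity. Let $g$ be a standard Gaussian vector. We must show that $h(X+\eps g)\le h(X)+C\eps^{1/5}n$ for $\eps\le1$.

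Recall that $h(Y)\le\E V(Y)$ for every random vector $Y$, and that $\min V\le h(X)=\E V(X)\le\min V+n$; see \cite{BM}. By Markov's inequality, the convex body $\mathcal K=\{V\le\min V+2n\}$ has probability at least $1/2$.

Let $(a,b)$ be a random pair of points of $\mathcal K$, and let $X'$ be a copy of $X$, with $X$, $X'$ and $(a,b)$ independent. Let $0<\alpha\le1$ and $W=\sqrt\alpha X'$. Rescale each of the sums below to a convex combination and use $h\le\E V$. This gives
$$
h(X+\alpha a+W)\le h(X)+4\sqrt\alpha\,n,\qquad h(W+\alpha b)\le h(W)+3\sqrt\alpha\,n .
$$
The sum of the left sides is at least the joint entropy of these two vectors. That entropy equals $h(X+\alpha(a-b),W+\alpha b)$, which is at least $h(X+\alpha(a-b))+h(W)$. Hence
\begin{equation}\label{KK}
h(X+\alpha(a-b))\le h(X)+7\sqrt\alpha\,n .
\end{equation}

Apply Theorem \ref{pisier} to $\mathcal K-\mathcal K$. Let $r_1\le\dots\le r_n$ be the semi--axes of $\mathcal E$, and let $P_j$ project onto the first $j$ axes. The vector $P_jX$ is log--concave. By Theorem \ref{slicing}, and Theorem \ref{pisier} with $t=n/j$,
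$$
\tfrac12C^{-j}\le\vol_j(P_j\mathcal K)\le e^{Cj}(n/j)^j(Cr_j/\sqrt j)^j .
$$
Thus $r_j\ge c\sqrt n\,(j/n)^{3/2}$.

Let $U$ be uniform in the box $\prod_j[-r_j/\sqrt n,r_j/\sqrt n]\subset\mathcal E$ and independent of $X$ and $g$. With $t=\alpha^{-1/3}$, write $U=y+t(a-b)$, where $y,a,b$ are measurable functions of $U$, $a,b\in\mathcal K$, and $y$ takes at most $e^{Cn/t}$ values. Conditioning on $y$ and using (\ref{KK}), we get
$$
h(X+\alpha U)-h(X)\le Cn/t+7\sqrt{\alpha t}\,n\le C\alpha^{1/3}n .
$$

If $u$ is uniform in $[-1,1]$, comparison with the density proportional to $\exp(-\operatorname{dist}(\cdot,[-1,1])/s)$ gives
$$
h(u+sg_1)-h(u)\le\log(1+s)+\min(1,s)\le2\sqrt s .
$$
Summing over the coordinates,
$$
h(\alpha U+\eps g)-h(\alpha U)\le C\sqrt{\eps/\alpha}\sum_j(n/j)^{3/4}\le C\sqrt{\eps/\alpha}\,n .
$$
By submodularity of entropy for independent sums,
$$
h(X+\eps g)\le h(X+\alpha U+\eps g)\le h(X+\alpha U)+h(\alpha U+\eps g)-h(\alpha U).
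$$
The choice $\alpha=\eps^{3/5}$ proves the bound. The last assertion follows from Theorem \ref{entropy}.
\end{proof}

\section{Examples}

\noindent Here we give some entropy continuous sequences, and one sequence that shows the limits of the method.

\begin{ej}[Convex bodies]
Theorem \ref{logconcave} applies to the uniform law on any convex body of $\HH_N$ whose covariance is that of $G$. The limit need not be the circular law.

For instance, let $Z$ be uniform in the operator norm ball of $M_N(\C)$. It is distributed as an $N\times N$ corner of a Haar unitary of size $2N$, so it is isotropic with entries of variance $1/2N$. It converges to an $R$--diagonal operator $T$ for which $|T|^2$ has the arcsine law $\mu$ on $[0,1]$. Here $S_\mu(z)=(z+2)/(z+1)$, and we recover the known law of the moduli of the eigenvalues,
$$
\mathcal G(\mu)([0,r])=\frac{r^2}{1-r^2},\qquad 0\le r\le1/\sqrt2 .
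$$
The Theorem also gives convergence for every $*$--polynomial in independent copies of $Z$.
\end{ej}

\begin{ej}[Matrix models]
Let $X_N$ have density proportional to $e^{-N^2\Phi_N}$, where $\Phi_N$ is smooth but not necessarily convex. De Bruijn's identity and the monotonicity of Fisher information give
$$
I_\eps(X_N)\le\tfrac12\eps^2N^2\,\E\norm{\nabla\Phi_N(X_N)}_2^2 .
$$
So $X_N$ is entropy continuous if the last expectation stays bounded.
\end{ej}

\begin{ej}[Optimality]
A complex Ginibre matrix can be written as $Z=U(D+T)U^*$ with $U,D,T$ independent. Here $U$ is a Haar unitary, $D$ is diagonal, and $T$ is strictly upper triangular with independent complex Gaussian entries of variance $1/N$. Let $S$ be the upper triangular shift and put
$$
Z'=U(D+T+10S)U^* .
$$
The relative entropy of $Z'$ with respect to $Z$ is at most $100N^2$, and the eigenvalues of $Z'$ obey the circular law. On the other hand, $\norm Z\le3$ with probability tending to one. Then, for $|z|\le1$, all singular values of $z-Z'$ but one are at least $6$.

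Take $p=(x_1+ix_2)/\sqrt2$, and let $X'$ be the Hermitian pair with $p(X')=Z'$. It follows that for every $\eta>0$, $X'\in\BB_N(20,1,\eta)$ with probability tending to one. By (\ref{DV}), for large $N$,
$$
\PP\big(G\in\BB_N(20,1,\eta)\big)\ge e^{-101N^2}.
$$
So the speed in Theorem \ref{main} is optimal. Moreover $I_1(X')=O(N^2)$. Thus boundedness of $N^{-2}I_\eps$, as opposed to its smallness, does not keep a random tuple out of $\BB_N$.
\end{ej}

\section{Geometric means and Lyapunov exponents}

\noindent Let $X_N$ be entropy continuous and converge in distribution to $x$. Put $T_N=p(X_N)$ and $T=p(x)$. Denote by $\nu_{N,n}$ the eigenvalue distribution of $((T_N^*)^nT_N^n)^{1/2n}$. Denote by $\nu_{N,\infty}$ and $\nu$ the images of $\mu_{T_N}$ and $\mu_T$ under $z\mapsto|z|$. Theorem \ref{HST} computes the limit of $\nu_{N,n}$ when $N\to\infty$ first. We now show that the order does not matter.

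\begin{teo}
For every sequence $n=n(N)\to\infty$, the value $\infty$ being allowed, $\nu_{N,n}\to\nu$ weakly in probability. If $T$ is $R$--diagonal and $|T|^2$ has law $\mu$, the limit is $\mathcal G(\mu)$.
\end{teo}

\begin{proof}
For $t>0$ put $\Phi_t(\lambda)=\int\log^+(s/t)\,d\lambda(s)$. By Horn's inequality applied to powers of $T_N/t$, the sequence $n\Phi_t(\nu_{N,n})$ is subadditive in $n$. Together with Weyl's inequality this gives, for each fixed $j$,
$$
\Phi_t(\nu_{N,\infty})\le\Phi_t(\nu_{N,n})\le\Phi_t(\nu_{N,j})+\frac jn\,\Phi_t(\nu_{N,1}).
$$
By Theorem \ref{entropy}, the left side is asymptotically at least $\Phi_t(\nu)$. By convergence of moments, the right side tends to the value of $\Phi_t$ at the law of $((T^*)^jT^j)^{1/2j}$. This value tends to $\Phi_t(\nu)$ as $j\to\infty$, by Theorem \ref{HST}.

Hence $\Phi_t(\nu_{N,n})\to\Phi_t(\nu)$ in probability for every $t$. As a function of $\log t$, $\Phi_t(\lambda)$ is convex with right derivative $-\lambda((t,\infty))$. Weak convergence follows.
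\end{proof}

\noindent The Lyapunov exponents of the periodic sequence $Z_1,\dots,Z_j,Z_1,\dots,Z_j,\dots$ are the numbers $\frac1j\log|\lambda|$, where $\lambda$ runs over the eigenvalues of $Z_j\cdots Z_1$.

\begin{cor}
Let $(Z_1,\dots,Z_j)$ be an entropy continuous sequence of tuples of $N\times N$ matrices. Assume that it converges in $*$--distribution to $*$--free $R$--diagonal operators $T_1,\dots,T_j$, where each $|T_i|^2$ has law $\mu$ and $\mu(\{0\})=0$. Then the empirical distribution of the Lyapunov exponents of the periodic sequence converges weakly in probability to the image of $\mathcal G(\mu)$ under the logarithm.
\end{cor}

\begin{proof}
The product $T=T_j\cdots T_1$ is $R$--diagonal, and $|T|^2$ has law $\mu^{\boxtimes j}$. By Theorems \ref{entropy} and \ref{HST}, the moduli of the eigenvalues of $Z_j\cdots Z_1$ have limit law $\mathcal G(\mu^{\boxtimes j})$. Their $j$--th roots therefore have limit law $\mathcal G(\mu)$, which has no atom at zero.
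\end{proof}

\end{document}
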